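# Weighted Job Interval Selection Below Factor Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Weighted Job Interval Selection problem, every job has a list of time intervals, each with a profit. The goal is to choose disjoint intervals of maximum total profit, at most one per job. For arbitrary profits, the best approximation ratio has been 2 for about 25 years, even in the special case of one machine with release times and deadlines. We give a randomized polynomial-time 1.95-approximation, which extends to weighted throughput maximization on unrelated machines. For a single machine with release times and deadlines we also give a $(4/3+\epsilon)$-approximation in quasi-polynomial time.

## 1 Introduction

A shared resource often receives more requests than it can serve. Its operator must then decide which requests to accept and when to serve them.

Consider a ground station with one antenna. A satellite can send its data during any of several passes, and one transmission is enough. Some transmissions are worth far more than others, and one long transmission may displace many short ones.

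The local ratio technique collects half of the optimal profit in this setting [3, 7]. When all profits are equal, one can do better by cutting the time horizon into blocks that hold few jobs each [10]. With arbitrary profits, a block suited to one valuable job may hold an unbounded number of cheap jobs that together matter just as much. Whether the factor 2 can be beaten for arbitrary profits has remained open. We show that it can.

### 1.1 Problem Definition

An instance of the *Weighted Job Interval Selection problem* (WJISP) is a set of $N$ half-open intervals. Each interval $I$ belongs to one job and has a profit $p_I>0$. Intervals of the same job may differ in length and profit. A *schedule* is a set of pairwise disjoint intervals containing at most one interval of each job. We seek a schedule of maximum profit, and denote this profit by $\mathrm{OPT}$.

In *Weighted Throughput* the intervals are given implicitly. Each of $n$ jobs has a release time $r_j$, a deadline $d_j$, a length $\lambda_j>0$ and a profit $p_j$, all encoded in binary. The profit is earned if the job runs without interruption inside $[r_j,d_j)$. On *unrelated machines*, all four numbers may depend on the machine.

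A randomized $\alpha$-approximation always returns a feasible solution and has expected profit at least $\mathrm{OPT}/\alpha$. For a vector $x$ and a set $A$ of intervals, we call $x(A)=\sum_{I\in A}x_I$ the *mass* of $A$.

### 1.2 Our Results

**Theorem 1.** *WJISP has a randomized polynomial-time $1.95$-approximation.*

The proof adapts the treatment of long time horizons in the multistage knapsack algorithm of Fairstein, Kulik, Naor and Raz [12], which builds on [5]. They cut the horizon at shifted points and solve the bounded pieces separately. The damage near a cut is charged to the profit of a long element, which is possible because they assume a bounded profit-cost ratio.

WJISP comes with no such assumption, so we create a substitute. We stretch the time axis according to a fractional solution, so that the fractional profit in any range is bounded by its length. We then cut the horizon once for each scale of profits. The pieces can be handled by enumeration, and the damage near the ends of a valuable interval is charged to its profit. In the resulting nested structure, each job makes up to two attempts at distant locations. The second attempt provides the gain over $1/2$.

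The exponent of the running time is a very large constant. Neither it nor the ratio has been optimized.

A second cutting argument reduces the number of relevant start times to a polynomial, and gives the next result.

**Theorem 2.** *Weighted Throughput on any number of unrelated machines has a randomized polynomial-time $1.95$-approximation.*

On one machine, more time buys a much better ratio.

**Theorem 3.** *For every fixed $\epsilon>0$, Weighted Throughput on one machine has a randomized $(4/3+\epsilon)$-approximation whose running time is $n^{O_\epsilon(\log^3 n)}$ times a polynomial in the input length.*

### 1.3 Related Work

Spieksma [22] proved that job interval selection is APX-hard even with unit profits, and that its natural LP has integrality gap 2. Bar-Noy, Guha, Naor and Schieber [4] studied the weighted problem through this LP. Combinatorial algorithms with ratio 2 for WJISP, and $2+\epsilon$ for Weighted Throughput, are due to Bar-Noy et al. [3] and Berman and DasGupta [7]. To our knowledge, these were the best ratios in the settings of all three theorems, even allowing quasi-polynomial time.

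For unit profits, Chuzhoy, Ostrovsky and Rabani [10] obtained $e/(e-1)+\epsilon$. Beniaminy, Nutov and Ovadia [6] extended this to bounded profits. For unweighted throughput on identical machines, the ratio was improved by Im, Li and Moseley [17], then to $4/3+\epsilon$ by Armbruster et al. [2], to $17/13+\epsilon$ by Tong and Xu [23], and to $12/11+\epsilon$ by Cherniavskii et al. [9].

With arbitrary profits, ratios below 2 were known under additional assumptions. These include two or more identical machines [4, 7, 17], speed augmentation [18], and one machine with a constant number of distinct release times or deadlines [19].

We use several known techniques: shifted grids [16] and their nested version [11], sampling one configuration per block [10], and round-or-cut [8]. The first attempt of a job is a form of fair contention resolution [13], attenuated in the spirit of Alaei [1]. Theorem 3 combines geometric grouping [20], the tree rounding of Garg, Konjevod and Ravi [14] applied to labelings as in [21], and the bound of $3/4$ for a job with two boundary options used in [2].

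**Organization.** Section 2 proves Theorem 1, and Section 3 proves Theorem 2. Appendix A verifies a numerical claim. Theorem 3 is proved in Appendix B.

## 2 Approximation Algorithm for WJISP

Section 2.1 turns a fractional solution into a nested family of cells, each with a distribution over schedules. Section 2.2 rounds this structure, and Section 2.3 shows how to find the fractional solution.

Throughout this section, $\epsilon=1/k$ with $k=10^5$. By shrinking the intervals slightly, we may assume that all $2N$ endpoints are distinct.

For every job $j$ and every two endpoints $s<e$, the incidence vector of a schedule satisfies

$$x\big(\{I: I\supseteq[s,e)\}\cup\{I\text{ of job }j: I\subseteq[s,e)\}\big)\le1, \tag{1}$$

because any two intervals in this set conflict. A *fractional solution* is a vector $x\ge0$ satisfying (1). Taking consecutive endpoints shows that the mass covering any point is at most 1. Taking the extreme endpoints shows that every job has mass at most 1.

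### 2.1 Cutting the Time Horizon

Fix a fractional solution $x$, let $P=p\cdot x$, and ignore intervals with $x_I=0$.

**Definition 4.** The *stretched axis* is obtained by replacing each endpoint of each interval $I$ with a segment of length $p_Ix_I$, and concatenating these segments in their original order. The two segments of $I$ are its *tips*. On the stretched axis, $I$ runs from the beginning of its left tip to the end of its right tip.

Stretching preserves which pairs overlap, the order of the left endpoints, and the order of the right endpoints. Hence the schedules are unchanged and every point is still covered by mass at most 1. Inequality (1) also still holds when $[s,e)$ is the convex hull of some of the intervals.

From now on, all lengths refer to the stretched axis, whose total length is $2P$. The tips are disjoint, so for every range $W$ and every interval $J$,

$$\sum_{I\subseteq W}p_Ix_I\le\frac{|W|}{2},\qquad \sum_{I\text{ has a tip in }J}p_Ix_I\le|J|. \tag{2}$$

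**Lemma 5.** *Let $\Gamma=k^{3k}$. In polynomial time one can discard intervals contributing at most $4\epsilon P$ to $p\cdot x$, divide the others into levels $1,2,\dots$, and cut the axis into cells of length $L_\ell$ for each level $\ell$, so that the following hold.*

1. *$L_\ell=\Gamma L_{\ell+1}$, and every cell of level $\ell+1$ lies in a cell of level $\ell$.*
2. *Every interval $I$ of level $\ell$ lies in one cell of level $\ell$ and satisfies $L_{\ell+1}\le\epsilon p_I$.*
3. *If $I$ has level $\ell$, then any set with at most one interval from each level $\ell'>\ell$, and no other intervals, has profit at most $\epsilon p_I$.*

*Proof.* First discard every $I$ with $|I|>kp_I$. The loss is at most $\epsilon\sum_I|I|x_I\le2\epsilon P$.

Next classify the intervals by $\lfloor\frac13\log_kp_I\rfloor \bmod k$ and discard the cheapest class, losing at most $\epsilon P$. There are now thresholds $U_1>U_2>\cdots$ with $U_\ell=\Gamma U_{\ell+1}$ such that every remaining profit lies in some range $[k^3U_{\ell+1},U_\ell)$. This range defines level $\ell$. The number of levels is polynomial in the input length.

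Set $L_\ell=k^2U_\ell$. An interval $I$ of level $\ell$ satisfies $L_{\ell+1}\le\epsilon p_I$ and $|I|\le kp_I<\epsilon L_\ell$. Part 3 follows from $\sum_{\ell'>\ell}U_{\ell'}\le2U_{\ell+1}\le2\epsilon^3p_I$.

Choose the cut points from the last level to the first. At level $\ell$, let $o$ be a cut point of level $\ell+1$, or $o=0$ for the last level. Consider the $k$ sets

$$o+i\epsilon L_\ell+L_\ell\mathbb Z,\qquad i=0,\dots,k-1.$$

Each consists of cut points of level $\ell+1$, if that level exists. An interval of level $\ell$ is cut by at most one of these sets. Choose the set that cuts the least fractional profit of level $\ell$, and discard the level-$\ell$ intervals it cuts. Over all levels, this loses at most $\epsilon P$. ∎

An interval *belongs* to the cell of its own level that contains it. Level $h$ is *above* level $\ell$ if $h<\ell$.

**Definition 6.** An interval $J$ of level $h$ *shadows* a cell $C$ of level $\ell>h$ if $J$ contains the cell of level $h+1$ that contains $C$. The set of intervals shadowing $C$ is denoted by $\mathrm{Sh}(C)$.

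**Lemma 7.** *In polynomial time one can find one of the following.*

- *An inequality of encoding length $\mathrm{poly}(N)$ that holds for all schedules and is violated by $x$.*
- *A vector $0\le z\le x$ on the remaining intervals with $p\cdot z\ge(1-6\epsilon)P$, such that $y(C):=1-z(\mathrm{Sh}(C))$ is positive for every cell $C$. Moreover, for each $C$ one can sample a schedule of intervals belonging to $C$ that contains each such interval $I$ with probability exactly $z_I/y(C)$.*

*Proof.* Consider a cell $C$ of level $\ell$ to which some interval belongs. Let $\hat y=1-x(\mathrm{Sh}(C))$, which is positive since no point is covered by mass more than 1. The intervals of $C$ have profit at least $L_\ell/\Gamma$ each, so by (2) their total mass is at most $\Gamma$.

Call a job *heavy* if its mass in $C$ exceeds $\epsilon^2$. Call an interval $I$ of $C$ *minor* if its job is not heavy and $|I|\le\epsilon^3p_I$. Call it *major* otherwise.

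*Major intervals.* There are at most $\Gamma k^2$ heavy jobs, and at most $\Gamma k^3$ disjoint intervals of $C$ satisfy $|I|>\epsilon^3p_I$. Schedules of major intervals therefore have constant size, and we can list them all.

By linear programming, test whether $x/\hat y$, restricted to the major intervals, is a convex combination of these schedules. If it is not, then some vertex $\alpha$ of the polytope $\{\alpha\ge0:\alpha(S)\le1\text{ for every listed }S\}$ satisfies $\alpha\cdot x>\hat y$. Thus $x$ violates

$$\alpha\cdot x+x(\mathrm{Sh}(C))\le1 .$$

This inequality holds for all schedules: a schedule contains at most one interval of $\mathrm{Sh}(C)$, and if it contains one, it contains no interval of $C$. The encoding length is $\mathrm{poly}(N)$ because $\alpha$ is a vertex of a system with coefficients in $\{0,1\}$.

We may now assume that the test succeeds in every cell.

*Minor intervals.* Let each non-heavy job independently pick at most one of its minor intervals, choosing $I$ with probability $k^2x_I$. Drop every picked interval that has a tip inside another picked interval. What remains is a schedule.

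The probability $q_I$ that $I$ remains is a product over jobs and can be computed exactly. By (2), with sums over the minor intervals of $C$,

$$\sum_Ip_I(k^2x_I-q_I)\le k^4\sum_Jx_J|J|\le k\sum_Jp_Jx_J .$$

Hence $\sum_Ip_I\epsilon^2q_I\ge(1-\epsilon)\sum_Ip_Ix_I$.

*Combining the two.* Set $z_I=(1-\epsilon)x_I$ for major intervals and $z_I=(1-\epsilon)\epsilon^2q_I$ for minor ones. Then $p\cdot z\ge(1-\epsilon)^2(1-4\epsilon)P\ge(1-6\epsilon)P$. Since $z\le(1-\epsilon)x$, we also have $y(C)\ge\max\{\hat y,\epsilon\}$.

In cell $C$, use the major distribution with probability $1-\epsilon$ and the minor one with probability $\epsilon$. A major interval appears with probability $z_I/\hat y$, and a minor one with probability $\epsilon q_I\ge z_I/\epsilon$. Both are at least $z_I/y(C)$. Dropping intervals with suitable probabilities makes the marginals exact. ∎

### 2.2 Rounding the Cut Instance

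Fix $z$ as in Lemma 7, and ignore intervals with $z_I=0$. We call the schedule sampled by a cell its *offer*.

An *agent* is a pair consisting of a job and a level, and it owns the intervals of that job at that level. Each agent has its own circle $[0,1)$. Going through the agent's cells from left to right, assign them consecutive *arcs*, starting at 0. The length $m$ of an arc is the $z$-mass of the agent in that cell. Part of the circle may stay unassigned.

For two cells of the same level, let

$$Y(C,C')=1-z(\mathrm{Sh}(C)\cap\mathrm{Sh}(C')).$$

If $u$ lies in an agent's arc for $C$ and $u'$ lies in its arc for $C'$, then

$$Y(C,C')\ge|u-u'|. \tag{3}$$

Indeed, the agent's intervals in the cells from $C$ to $C'$ have mass at least $|u-u'|$. Every interval shadowing both cells contains their convex hull and has a different level. So (3) follows from (1).

Set

$$\eta=\tfrac1{19},\qquad b=1-\eta,\qquad\theta=0.27,\qquad\pi_0=1-e^{-8},$$

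$$\pi(y)=\min\Big\{\pi_0,\frac1{b+y}\Big\},\qquad T(y)=-\ln(1-\pi(y)),\qquad\tau(y)=\max\Big\{0,1-\frac y\eta\Big\}.$$

An interval $I$ in a cell with $y(C)=y$ will be tried in a first attempt with probability $\pi(y)z_I$. This alone beats $1/2$ when $y\ge\eta$. Cells with $y<\eta$ are almost fully shadowed, and they receive second attempts at rate $\tau(y)$. The next claim, proved in Appendix A, says that the offers can support both attempts with room to spare.

**Claim 8.** *For all $y\in(0,1]$, $\;y\,(T(y)+36\tau(y))\le1-\theta$.*

Each agent uses two independent Poisson processes.

- The first has rate 1 on $[0,1)\times[0,\infty)$. A point $(u,t)$ with $u$ in the arc of $C$ is *marked* if $t\le T(y(C))$.
- The second has rate 36 on $[0,1)$. A point in the arc of $C$ is *marked* independently with probability $\tau(y(C))$.

Points outside the arcs are unmarked. The number of marked points in an arc of length $m$ is Poisson with mean $\mu=m\,(T(y(C))+36\tau(y(C)))$. By Claim 8, $\mu\le(1-\theta)m/y(C)$, and $m/y(C)$ is the probability that $C$ offers the agent an interval. We can therefore generate the processes so that marked points occur only where there is an offer.

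**Algorithm 1 (Rounding).**

1. Every cell independently samples its offer.
2. Independently *activate* each offered interval with probability $(1-e^{-\mu})\,y(C)/m$, where $m$ and $\mu$ refer to its agent and cell. For each activated interval, draw the marked points of the corresponding arc, conditioned on there being at least one. All other arcs get no marked points. Draw the unmarked points independently.
3. An agent's *first point* $(u,t)$ is the point of its first process with the smallest $t$. Its *second point* $u'$ is the point of its second process nearest to $u+\frac12$ on the circle, if there is one. If the first (second) point is marked, the agent's offered interval in the corresponding cell is its first (second) *candidate*.
4. Call a cell *free* if no candidate shadows it. Each agent *selects* its first candidate if it exists and its cell is free. Failing that, it selects its second candidate under the same condition.
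5. For each selected interval $J$, say of level $h$, consider the at most two cells of level $h+1$ that meet $J$ but are not contained in it. Delete all selected intervals of levels $\ell>h$ inside these cells.
6. For each job, output its most profitable remaining interval.

The construction has four properties.

- **(P1)** Each agent's processes have exactly the law described above. Given these processes, the interval offered to the agent in a cell with a marked point is $I$ with probability $z_I/m$.
- **(P2)** Given the offers, activations are independent, and each has probability at most $1-\theta$.
- **(P3)** Steps 1–3 are independent across levels.
- **(P4)** An interval $I$ of cell $C$ is a first candidate with probability $\pi(y(C))z_I$, and a second candidate with probability at most $\tau(y(C))z_I$.

For (P1), note that an arc receives a marked point with probability exactly $1-e^{-\mu}$, and activation does not depend on which interval of the agent was offered. Property (P4) holds because $u$ and $u'$ are uniform, and $t$ is an independent exponential variable of mean 1.

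For a cell $C$ of level $\ell$, let $C_1\supseteq\dots\supseteq C_\ell=C$ be the cells containing it, and write $y_h=y(C_h)$. Then $y_1=1$. The level-$h$ intervals shadowing $C$ all belong to $C_h$, and they have mass $y_h-y_{h+1}$.

**Lemma 9.** *If $y(C)=y$, then*

$$\Pr[C\text{ is free}]\ge\frac{b+y}{b+1}\Big(1-\frac{\tau(y)^2}{36}\Big).$$

*Proof.* By (P4), the probability that no candidate of level $h$ shadows $C$ is at least

$$1-\Big(\frac1{b+y_h}+\tau(y_h)\Big)(y_h-y_{h+1})\ \ge\ \frac{b+y_{h+1}}{b+y_h}\Big(1-\frac{\tau(y_h)(y_h-y_{h+1})}{b}\Big).$$

The inequality uses $b+y_h\le1$ whenever $\tau(y_h)>0$. By (P3) we may multiply these bounds over $h<\ell$, and the first factors telescope. Since $\tau$ is non-increasing,

$$\frac1b\sum_h\tau(y_h)(y_h-y_{h+1})\le\frac1b\int_y^1\tau(w)\,dw=\frac{\eta\,\tau(y)^2}{2b}=\frac{\tau(y)^2}{36}.$$

So the product of the second factors is at least $1-\tau(y)^2/36$. ∎

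The next lemma is the source of the improvement. Even when the cell of the second attempt is free, a distant first attempt fails with noticeable probability. The second attempt is therefore not redundant.

**Lemma 10.** *For cells $C,C'$ of the same level, possibly equal,*

$$\pi(y(C))\cdot\Pr[C\text{ is free}\mid C'\text{ is free}]\le\big(b+Y(C,C')\big)^{-\theta}.$$

*Proof.* Let $\ell$ be the common level, let $Y=Y(C,C')$, and let $y_h$ refer to $C$. Say that a cell is *hit at $h$* if a candidate of level $h$ shadows it. Let $\alpha_h$ be the probability that neither cell is hit at $h$. Let $\beta_h$ be the probability that $C$ is hit at $h$ and $C'$ is not. By (P3),

$$\Pr[C\text{ is free}\mid C'\text{ is free}]=\prod_{h<\ell}\frac{\alpha_h}{\alpha_h+\beta_h}.$$

Let $w_h$ be the mass of the level-$h$ intervals that shadow $C$ but not $C'$. We first show that

$$\beta_h\ge\theta\,\pi(y_h)\,w_h. \tag{4}$$

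Fix such an interval $J$, and condition on offers that include $J$. At most one offered interval $J'$ of level $h$ shadows $C'$, and $J'\ne J$. If $J'$ exists, it is inactive with probability at least $\theta$, by (P2).

Conditioning on $J'$ being inactive does not lower the probability that $J$ is a first candidate. If $J$ and $J'$ have different agents, the two events are independent. If they have the same agent, they belong to different cells. The conditioning then only removes marked points from another arc, which cannot stop $J$ from being the first candidate.

Thus, with probability at least $\theta\pi(y_h)z_J$, the interval $J$ is a first candidate and $C'$ is not hit at $h$. These events are disjoint for different $J$, since the intervals overlap and belong to the same cell. Summing proves (4).

The levels $h<\ell$ with $\pi(y_h)=1/(b+y_h)$ form an initial segment $1,\dots,g$, with $g=0$ if $\ell=1$. For these levels, (P4) gives

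$$\alpha_h\le1-\frac{y_h-y_{h+1}}{b+y_h}=\frac{b+y_{h+1}}{b+y_h}.$$

Combining this with (4) and the inequality $(1+s)^\theta\le1+\theta s$, we get

$$\frac{\alpha_h}{\alpha_h+\beta_h}\le\Big(1+\frac{\theta w_h}{b+y_{h+1}}\Big)^{-1}\le\Big(\frac{b+y_{h+1}}{b+y_{h+1}+w_h}\Big)^{\theta}. \tag{5}$$

Let $h^*\le\ell$ be the last level at which one cell contains both $C$ and $C'$, or $0$ if there is none. There are three cases.

1. If $h<h^*$, the same level-$h$ intervals shadow both cells. So $w_h=0$ and $y_{h+1}\ge Y$.
2. If $h=h^*$, then $y_{h+1}+w_h=Y\le y_h$.
3. If $h>h^*$, no level-$h$ interval shadows both cells. So $y_{h+1}+w_h=y_h\le Y$.

Write $\tilde y_h=\min\{y_h,Y\}$. In every case, the right side of (5) equals $\big((b+\tilde y_{h+1})/(b+\tilde y_h)\big)^\theta$. Multiply over $h\le g$, and bound the other factors by 1. As $\tilde y_1=Y$,

$$\Pr[C\text{ is free}\mid C'\text{ is free}]\le\Big(\frac{b+y_{g+1}}{b+Y}\Big)^\theta .$$

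Finally, $b+y_{g+1}\le1/\pi(y(C))$. If $g+1=\ell$, this follows from the definition of $\pi$. Otherwise $b+y_{g+1}<1/\pi_0\le1/\pi(y(C))$. The left side of the lemma is therefore at most $\pi(y(C))^{1-\theta}(b+Y)^{-\theta}\le(b+Y)^{-\theta}$. ∎

**Lemma 11.** *Every interval $I$ is selected in Step 4 with probability at least $0.5133\,z_I$.*

*Proof.* Let $I$ belong to $C'$, and let $y=y(C')$. Whether a cell is free depends only on the levels above it. So $I$ is selected as a first candidate with probability $\pi(y)z_I\Pr[C'\text{ is free}]$.

For the second attempt, condition on the agent's second process being nonempty, which has probability $1-e^{-36}$. Write $u'=u+\frac12+\xi \pmod 1$ with $|\xi|\le\frac12$. By rotational symmetry, $u'$ is uniform, and $u'$, $\xi$ and $t$ are independent. The variable $|\xi|$ is exponential with rate 72, conditioned to be at most $\frac12$. Hence $\mathbb E|\xi|\le1/72$. Also $|u-u'|\ge\frac12-|\xi|$.

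Fix $\xi$ and a marked $u'$ in the arc of $C'$. This determines $u$. Let $G(d)=1-(b+d)^{-\theta}$. If $u$ lies in the arc of a cell $C$, then the probability that $C'$ is free and the first attempt fails is

$$\Pr[C'\text{ is free}]-\pi(y(C))\Pr[C\text{ and }C'\text{ are free}]\ \ge\ \Pr[C'\text{ is free}]\cdot G\big(\tfrac12-|\xi|\big),$$

by Lemma 10 and (3). If $u$ lies in no arc, the first attempt always fails and the same bound holds.

We have $G(\frac12)>0.095$, and $0<G'\le\theta b^{-1-\theta}<0.29$ on $[0,\frac12]$. Therefore

$$(1-e^{-36})\,\mathbb E\,G\big(\tfrac12-|\xi|\big)\ge(1-e^{-36})\Big(0.095-\frac{0.29}{72}\Big)>0.09 .$$

Write $\tau=\tau(y)$. Adding the two attempts, and using (P1) and Lemma 9,

$$\Pr[I\text{ is selected}]\ge\frac{z_I}{b+1}\cdot F,\qquad F=(b+y)\Big(1-\frac{\tau^2}{36}\Big)\big(\pi(y)+0.09\,\tau\big).$$

If $y\ge\eta$, then $\tau=0$ and $F=(b+y)\pi(y)\ge\pi_0$. If $y<\eta$, then $b+y=1-\tau/19$ and $\pi(y)=\pi_0$, so

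$$F\ge\Big(1-\frac\tau{19}\Big)\Big(1-\frac\tau{36}\Big)(\pi_0+0.09\,\tau).$$

The right side is log-concave in $\tau\in[0,1]$. It equals $\pi_0$ at $\tau=0$ and exceeds 1 at $\tau=1$, so again $F\ge\pi_0$. The lemma follows from $\pi_0/(b+1)=\frac{19}{37}(1-e^{-8})>0.5133$. ∎

It remains to pay for the conflicts at the ends of selected intervals.

**Lemma 12.** *Algorithm 1 returns a schedule of expected profit at least $(1-\epsilon)(0.5133-4\epsilon)\,p\cdot z$.*

*Proof.* Selected intervals of the same level are disjoint, since they come from one offer or lie in different cells. Suppose that selected intervals $J$ and $I$, of levels $h<\ell$, overlap. The cell of level $h+1$ containing $I$ meets $J$. It is not contained in $J$, because the cell of $I$ is free. So Step 5 deletes $I$, and the output is a schedule.

By (P4), each interval $I$ is a candidate with probability at most $2z_I$. Fix $J$ of level $h$. By (2), the candidates of levels $\ell>h$ in its two end cells have expected profit at most $2L_{h+1}\le2\epsilon p_J$. By (P3), this remains true given that $J$ is a candidate. The expected loss in Step 5 is thus at most

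$$\sum_J2z_J\cdot2\epsilon p_J=4\epsilon\,p\cdot z .$$

Each agent selects at most one interval. By part 3 of Lemma 5, Step 6 retains at least a $1-\epsilon$ fraction of the remaining profit. Lemma 11 completes the proof. ∎

The algorithm needs only the first and second point of each agent. They can be sampled with polynomially many bits of precision and exponentially small error. Feasibility does not depend on this precision.

### 2.3 Finding the Fractional Solution

We use the following property of the ellipsoid method [15, Section 6.4]. Given a separation oracle for a rational polytope and a bound on its facet complexity, the method finds a point of the polytope, or reports that it is empty, in oracle-polynomial time.

*Proof of Theorem 1.* For a target $V$, let $Q_V$ be the convex hull of all schedules intersected with $\{x:p\cdot x\ge V\}$. Its facet complexity is polynomial. Run the ellipsoid method on $Q_V$, and answer a query $x$ as follows.

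1. If $x$ violates non-negativity, (1), or $p\cdot x\ge V$, return the violated inequality.
2. Otherwise apply Lemma 7. If it gives an inequality, return that inequality. If it gives a vector $z$, stop.

Every answer is a correct separating inequality for $Q_V$. If the method outputs a point, process that point in the same way. When $V\le\mathrm{OPT}$, the polytope is nonempty and none of its points can be separated. We then obtain a vector $z$ with $p\cdot z\ge(1-6\epsilon)V$.

Try all targets $V=(1+\epsilon)^i\max_Ip_I$, for $i\ge0$, up to $N\max_Ip_I$. Apply Algorithm 1 to the best vector found. By Lemma 12, the expected profit is at least

$$\frac{(1-\epsilon)(1-6\epsilon)(0.5133-4\epsilon)}{1+\epsilon}\,\mathrm{OPT}>0.5132\,\mathrm{OPT}>\frac{\mathrm{OPT}}{1.95}. \qquad ∎$$

## 3 Weighted Throughput

A time window can allow exponentially many start times, since a start time may depend on the exact lengths of all earlier jobs. We cut these dependencies by deleting a small fraction of the profit, and use the freed time to absorb rounding errors.

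**Lemma 13.** *For every fixed $\epsilon\in(0,1)$ and each machine, one can compute in polynomial time a set $\Theta$ of $n^{O_\epsilon(1)}$ times with the following property. Every schedule on that machine can be turned into a schedule of a subset of its jobs that uses only start times in $\Theta$ and keeps at least a $1-\epsilon$ fraction of the profit.*

*Proof.* Number the scheduled jobs in order of execution, and let $s_i$ be their start times. Break ties between equal lengths in a fixed way. Choose $K$ with $2(1-\epsilon/2)^K\le\epsilon/2$.

Flag each job independently with probability $\epsilon/2$. Delete a job if it is flagged. Also delete it if, on one of its two sides, the $K$ nearest longer jobs exist and are all unflagged. Each job is deleted with probability at most $\epsilon$, so we can fix an outcome that loses at most an $\epsilon$ fraction of the profit.

Let $R$ be a set of at least $2K$ consecutive jobs. Then one of its $2K$ longest jobs is deleted. Indeed, the shortest of these has at least $K$ of the others on one side, and they include its $K$ nearest longer jobs on that side. Either one of those is flagged, or the shortest is deleted.

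Now reschedule the kept jobs from left to right. The first starts at its release time and becomes the *anchor*. For a later kept job $i$, let $a$ be the current anchor and let $R=\{a,\dots,i-1\}$.

If $R$ contains a deleted job, let $f$ be the longest one, and let $\delta$ be the power of two in $(\lambda_f/(2n),\lambda_f/n]$. Round up to a multiple of $\delta$ the length of every kept job of $R$ that is shorter than $f$. Let $\sigma_i$ be $r_a$ plus the sum of the possibly rounded lengths of the kept jobs of $R$. Start $i$ at $\max\{\sigma_i,r_i\}$. If $r_i>\sigma_i$, make $i$ the new anchor.

Rounding adds at most $n\delta\le\lambda_f$ in total. Hence $\sigma_i\le r_a+\sum_{j\in R}\lambda_j\le s_i$, and all deadlines are met. As $R$ grows with a fixed anchor, no rounded length decreases, so the jobs do not overlap.

Each start time is the sum of a release time, fewer than $2K$ exact lengths, and a multiple $q\delta$ with $0\le q\le2n^2$. There are at most $n$ possible values of $\delta$. Let $\Theta$ consist of all $n^{O(K)}$ such sums. ∎

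*Proof of Theorem 2.* Apply Lemma 13 with $\epsilon=10^{-4}$ to every machine. List all feasible executions with start times in the resulting sets, and place the time axes of the machines one after another. This gives a WJISP instance of polynomial size. The proof of Theorem 1 yields expected profit at least $0.5132\,(1-10^{-4})\,\mathrm{OPT}>\mathrm{OPT}/1.95$. ∎

## References

1. S. Alaei. Bayesian combinatorial auctions: expanding single buyer mechanisms to many buyers. *SIAM J. Comput.*, 2014.
2. A. Armbruster, F. Grandoni, A. Tinguely, A. Wiese. Improved approximation algorithms for non-preemptive throughput maximization. *STOC*, 2026. arXiv:2603.29451.
3. A. Bar-Noy, R. Bar-Yehuda, A. Freund, J. Naor, B. Schieber. A unified approach to approximating resource allocation and scheduling. *J. ACM*, 2001.
4. A. Bar-Noy, S. Guha, J. Naor, B. Schieber. Approximating the throughput of multiple machines in real-time scheduling. *SIAM J. Comput.*, 2001.
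5. E. Bampis, B. Escoffier, A. Teiller. Multistage knapsack. *MFCS*, 2019.
6. I. Beniaminy, Z. Nutov, M. Ovadia. Approximating interval scheduling problems with bounded profits. *ESA*, 2007.
7. P. Berman, B. DasGupta. Multi-phase algorithms for throughput maximization for real-time scheduling. *J. Comb. Optim.*, 2000.
8. R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. *SODA*, 2000.
9. M. Cherniavskii, M. Koshelev, A. Kupavskii, S. Moiseev, F. Ozhegov, A. Shekhovtsov. A $(12/11+\varepsilon)$-approximation for nonpreemptive throughput maximization. arXiv:2611.24201, 2026.
10. J. Chuzhoy, R. Ostrovsky, Y. Rabani. Approximation algorithms for the job interval selection problem and related scheduling problems. *Math. Oper. Res.*, 2006.
11. T. Erlebach, K. Jansen, E. Seidel. Polynomial-time approximation schemes for geometric intersection graphs. *SIAM J. Comput.*, 2005.
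12. Y. Fairstein, A. Kulik, J. Naor, D. Raz. General knapsack problems in a dynamic setting. *APPROX*, 2021. arXiv:2105.00882.
13. U. Feige, J. Vondrák. Approximation algorithms for allocation problems: improving the factor of $1-1/e$. *FOCS*, 2006.
14. N. Garg, G. Konjevod, R. Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. *J. Algorithms*, 2000.
15. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
16. D. Hochbaum, W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. *J. ACM*, 1985.
17. S. Im, S. Li, B. Moseley. Breaking $1-1/e$ barrier for nonpreemptive throughput maximization. *SIAM J. Discrete Math.*, 2020.
18. S. Im, S. Li, B. Moseley, E. Torng. A dynamic programming framework for non-preemptive scheduling problems on multiple machines. *SODA*, 2015.
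19. G. Karakostas, S. Kolliopoulos. Approximation algorithms for maximum weighted throughput on unrelated machines. *APPROX*, 2023.
20. N. Karmarkar, R. Karp. An efficient approximation scheme for the one-dimensional bin-packing problem. *FOCS*, 1982.
21. M. Dinitz, G. Kortsarz, S. Li. Degrees and network design: new problems and approximations. *APPROX*, 2024.
22. F. Spieksma. On the approximability of an interval scheduling problem. *J. Scheduling*, 1999.
23. W. Tong, Y. Xu. Coordinating boundaries: improved approximation algorithms for unweighted non-preemptive throughput maximization. arXiv:2610.34656, 2026.

## A Omitted Proof

*Proof of Claim 8.* If $y\le\eta$, then $T(y)=8$ and $y=(1-\tau)/19$, where $\tau=\tau(y)$. The expression equals $(1-\tau)(8+36\tau)/19$, which is at most $44^2/(144\cdot19)<0.71$.

If $y>\eta$, then $\tau(y)=0$ and $T(y)=\min\{8,\ln(1+1/w)\}$, where $w=y-\eta$. There are three ranges.

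- For $y\le0.09$, we have $yT(y)\le0.72$.
- For $0.09\le y\le0.2$, we have $T(y)<3.4$, so $yT(y)<0.68$.
- For $y\ge0.2$, the function $y\ln(1+1/w)$ is increasing. Its derivative is at least $\frac2{2w+1}-\frac{w+\eta}{w(w+1)}$, which is non-negative for $w\ge1/17$. Its value at $y=1$ is $\ln(37/18)<0.73$. ∎

## B Quasi-Polynomial Algorithm for a Single Machine

In this appendix we prove Theorem 3. We encode a near-optimal schedule as a labeling of a tree, in which each job can be claimed at only two leaves. We then round a linear program over such labelings.

### B.1 Reduction to Tree Labeling

Discard jobs that do not fit in their windows, and take $\Theta$ from Lemma 13. Create a *start leaf* for each $t\in\Theta$. For each job $j$, create two *terminals*: an opening terminal at $r_j$ and a closing terminal at $d_j-\lambda_j$.

Sort all these leaves by time. At equal times, put opening terminals first and closing terminals last. Build a balanced binary tree on this order. Its height is $O_\epsilon(\log n)$.

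A node is *inside* $j$ if all its leaves lie strictly between the terminals of $j$. A *type* is a pair $(v,c)$ of a node and a job length. It represents a slot of length $c$ that starts at a leaf of the subtree of $v$. Job $j$ can use any slot of this type if $v$ is inside $j$ and $c\ge\lambda_j$.

A *label* of a node has two parts.

- A possibly empty time range with ends in $\Theta\cup\{\infty\}$.
- A *balance* vector indexed by types. Its entries are integers in $[-n,n]$, and at most $\Delta=O_\epsilon(\log^2n)$ of them are nonzero.

The balance counts slots supplied minus slots claimed in the subtree. A labeling is *legal* if the following hold.

1. The root has balance zero and range $[\min\Theta,\infty)$.
2. The balances of two siblings add up to the balance of their parent, and their ranges partition its range.
3. A start leaf $t$ has balance zero or *supplies* one slot of type $(v,c)$. In the latter case, $t$ is in the subtree of $v$, and $[t,t+c)$ lies in the range of the leaf.
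4. A terminal of $j$ has balance zero or *claims* one slot of type $(v,c)$. In the latter case, $v$ is inside $j$ and $c\ge\lambda_j$.

A job is *served* if at least one of its terminals claims a slot. In a legal labeling, the supplied slots are disjoint, and supply equals demand for each type. The served jobs can therefore all be scheduled.

**Lemma 14.** *For a suitable $\Delta=O_\epsilon(\log^2 n)$, some legal labeling serves profit at least $(1-\epsilon)^2\mathrm{OPT}$ and has at most one claim per job.*

*Proof.* Apply Lemma 13 to an optimal schedule. Assign each scheduled job $j$ to the highest node $v$ that is inside $j$ and contains its start leaf. This node is not the root. Since its parent is not inside $j$, the subtree of the parent contains a terminal of $j$.

Let $K$ be the smallest power of two that is at least $1/\epsilon$. For each node $v$, rank its jobs $1,2,\dots$ by non-increasing length. Delete the least profitable residue class of ranks modulo $K$. A surviving job of rank $i$ then has a position $i'\le i-\lfloor i/K\rfloor$ among the survivors.

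Round $i'$ up to the next integer $i''$ with at most $1+\log_2K$ significant binary digits. Then

$$i'\le i''\le i'+\lfloor i'/K\rfloor\le i .$$

Let $c$ be the length of the job of rank $i''$. Give the job of rank $i$ a slot of type $(v,c)$, starting where the job of rank $i'$ started. This slot is long enough, and it lies within the old execution of the job of rank $i'$. So all slots are disjoint. Only $O(K\log n)$ values of $c$ occur for each $v$.

Let the job claim its slot at a terminal in the subtree of the parent of $v$. A type $(v,c)$ can then have nonzero balance only at proper descendants of that parent. For a fixed node, this leaves $O_\epsilon(\log n)$ choices of $v$, and hence $O_\epsilon(\log^2n)$ types.

Finally, assign the ranges from the top down. Split the range of a node at the start of the first slot supplied in its right subtree, or at the end of the range if there is no such slot. ∎

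### B.2 Rounding

A *history* of a node $u$ assigns labels to the root and to both children of every proper ancestor of $u$, obeying conditions 1–4 on these nodes. Two siblings have the same histories. There are $n^{O_\epsilon(\log^2n)}$ labels, and hence $n^{O_\epsilon(\log^3n)}$ histories.

Introduce a variable $\phi(H)\ge0$ for every history, with value 1 for the unique history of the root. For every inner node $u$ and every history $H$ of $u$, require

$$\phi(H)=\sum_{H'}\phi(H'),$$

where $H'$ ranges over the histories of the children of $u$ that extend $H$.

For a job $j$, let $u_j$ be the lowest common ancestor of its terminals, and let $H$ be a history of the children of $u_j$. Let $A_j(H)$ be the sum of $\phi$ over the histories of the opening terminal that extend $H$ and in which this terminal claims a slot. Define $B_j(H)$ in the same way for the closing terminal. Require

$$A_j(H)+B_j(H)\le\phi(H), \tag{6}$$

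and maximize $\sum_jp_j\sum_H\big(A_j(H)+B_j(H)\big)$.

*Proof of Theorem 3.* By Lemma 14, this linear program has value at least $(1-\epsilon)^2\mathrm{OPT}$. Solve it, and sample a labeling from the top down. At an inner node with history $H$, choose the extension $H'$ with probability $\phi(H')/\phi(H)$, and continue independently in the two subtrees. The result is legal, and every history $H$ occurs with probability $\phi(H)$.

Fix a job $j$, and condition on the history $H$ of the children of $u_j$. The two terminals lie in different subtrees. They therefore claim slots independently, with probabilities $\alpha=A_j(H)/\phi(H)$ and $\beta=B_j(H)/\phi(H)$. By (6), $\alpha+\beta\le1$. So $j$ is served with probability

$$\alpha+\beta-\alpha\beta\ \ge\ \alpha+\beta-\tfrac14(\alpha+\beta)^2\ \ge\ \tfrac34(\alpha+\beta).$$

Averaging over $H$ and summing over the jobs gives expected profit at least $\frac34(1-\epsilon)^2\mathrm{OPT}$. The running time is polynomial in the size of the linear program. Rescaling $\epsilon$ completes the proof. ∎
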